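# Perfect Diamagnetism of Charged Scalar Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a charged scalar field coupled to a dynamical electromagnetic field expels a weak applied magnetic field completely. This holds on the lattice in $d\ge3$ Euclidean dimensions, for general self-interactions, when the ungauged field is ordered and the charge $e$ is small. The free energy per site then rises by exactly $B^2/2$, up to a critical field of order $e\log(1/e)$. Its coefficient agrees with Abrikosov's classical value up to an additive constant depending only on $d$.

## I. Introduction

Simon [1] showed that a magnetic field cannot lower the free energy of spinless bosons. Jana [2] argued that the inequality $F(B)\ge F(0)$ extends to interacting scalar fields, also when the electromagnetic field is dynamical, and suggested that a weak enough field can be expelled altogether. On the lattice the inequality is a theorem of Brydges, Fröhlich and Seiler [3], and a loop-expansion proof is given in [4]. These results fix only the sign of the response. With a dynamical photon the rise in free energy per site is at most $B^2/2$, the cost of cancelling the applied field. It is natural to ask when this maximum is reached.

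For classical fields the answer is Abrikosov's [5]. Flux is expelled below a critical field proportional to the logarithm of the penetration depth, and there is a rigorous theory of this threshold for Ginzburg–Landau minimizers [6]. For fluctuating fields, a mass gap [7], long-range order in the Landau gauge [8] and vortices of positive mass or tension [9] have been obtained in special regions of the couplings. The response to an applied field has also been studied numerically [10]. We know of no proof of Abrikosov's logarithm with matter and photon both fluctuating, nor of complete expulsion throughout the ordered phase at small charge.

We prove both. Let $\beta$ be the hopping parameter and $m>0$ the order parameter of the ungauged theory. Apart from countably many $\beta$, and for small $e$, the free energy per site rises by exactly $B^2/2$ for $|B|<B_{c1}$, where

$$\frac{\beta m^2}{2}\le\liminf_{e\to0}\frac{B_{c1}}{e\log(1/e)}\le\limsup_{e\to0}\frac{B_{c1}}{e\log(1/e)}\le\frac{\beta m^2}{2}+W_d .\tag{1}$$

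Here $W_d$ is the lattice Green function at the origin, with $W_3\approx0.253$. The left side is Abrikosov's coefficient. Neither the self-coupling nor the fluctuations of the scalar field need be small.

The paper has two parts. The first treats the ungauged field. There we attach to each large block a classical energy that has controlled exponential moments and bounds the vorticity in the block. The second part restores the photon. The flux is located on long chains of blocks containing vortices, and the block energy shows that such chains are rare.

## II. Ungauged case

### A. The model

Let $d\ge3$, and consider the periodic lattice of side $L$. This side, and the sides of all cubes used to partition the lattice, are powers of two. The mass term and self-interaction are contained in a rotation invariant probability measure $\nu$ on $\mathbb C$. We assume $\nu(\{0\})=0$ and $\int\exp(c|\phi|^4)\,d\nu<\infty$ for some $c>0$. This covers every stable polynomial interaction in $|\phi|^2$ of degree at least two, and also fields of fixed length.

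For frozen phases $U$ on the bonds, put

$$Z(U;f)=\int f\,\exp\Big(\beta\sum_{xy}\mathrm{Re}\,\bar\phi_x\bar U_{xy}\phi_y\Big)\prod_x d\nu(\phi_x),\qquad Z(U)=Z(U;1).\tag{2}$$

Expectations at $U=1$ are written $\langle\cdot\rangle_0$. The pressure $p(\beta)=\lim L^{-d}\log Z(1)$ is convex. We fix a *regular* $\beta>0$, meaning one at which $p$ is differentiable. All but countably many $\beta$ are regular.

We write $\phi_S$ for the average over a set $S$ and $\|\cdot\|_S$ for the $\ell^2$ norm on $S$. Constants $c,C$ may depend on $d,\beta,\nu$ and on the fixed parameters $\varepsilon,K,M$ introduced below. They do not depend on $n$, $e$ or $L$ unless stated.

We use four standard tools.

*Chessboard estimate* [3,11]. Partition the lattice into equal cubes $q$, and let $f_q\ge0$ depend on the field in $q$. Then

$$Z\Big(U;\prod_q f_q\Big)\le\prod_q Z(U^q;f^q)^{|q|/L^d}.\tag{3}$$

Here $U^q,f^q$ are obtained by reflecting the contents of $q$ over the whole lattice, with $U^q=1$ on bonds between cubes. This follows by repeated Schwarz inequalities for the kernel $\exp(\beta\,\mathrm{Re}\,\bar\phi\phi')$, the phases on cut bonds being absorbed into the field on one side. Single sites, together with convexity in $t$, give

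$$Z(U)\le Z(1),\qquad\Big\langle\exp\sum_x t_x|\phi_x|^2\Big\rangle_0\le\exp\Big(C_t\sum_x t_x\Big)\quad(0\le t_x\le t).\tag{4}$$

*Gaussian domination* [12]. For every complex bond function $h$,

$$\langle\exp\mathrm{Re}(h,\nabla\phi)\rangle_0\le\exp(\|h\|^2/2\beta).\tag{5}$$

*Quadratic forms.* Suppose a real random vector obeys $\langle\exp(h,\xi)\rangle\le\exp(\sigma^2\|h\|^2/2)$ for all $h$. Integrating over Gaussian $h$ gives

$$\langle\exp(t\|T\xi\|^2)\rangle\le\exp(2t\sigma^2\,\mathrm{Tr}\,T^*T)\qquad\text{if }0\le 4t\sigma^2\|T\|^2\le1.\tag{6}$$

*Averages.* If a cube $q$ of side $a$ lies in a cube $Q$, then

$$|\phi_q-\phi_Q|\le Ca^{1-d/2}\|\nabla\phi\|_Q .\tag{7}$$

To see this, sum the Poincaré inequality along nested cubes of doubling side. The sum converges because $d\ge3$.

### B. The order parameter

Call a state *admissible* if it is a translation invariant Gibbs state with finite fourth moment. Limits of $\langle\cdot\rangle_0$ are admissible. For fixed-length fields the next lemma is due to Pfister [13]. Our proof uses the duplicated variables of [14].

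**Lemma 1.** *All admissible states have the same two-point function.*

*Proof.* Take two independent systems in a box. The first has boundary values $\eta$. The second, marked by primes, has real boundary values $\eta'\ge|\eta|$. Let $\mathbb E$ be the joint expectation and $G(y,x)=\langle\phi_y\bar\phi_x\rangle$. Write
$$\phi=r\,\mathrm e^{i(\sigma+\tau)},\qquad\phi'=r'\mathrm e^{i(\sigma-\tau)},\qquad r^\pm=(r'\pm r)/2 .$$

By the addition formula for the cosine, the joint exponent is a positive combination of terms $\rho\,w(\sigma)w(\tau)$, with $w$ real and $\rho$ a monomial in the $r^\pm$. Expand the exponential. Monomials odd in some $r_x^-$ integrate to zero, and the others are nonnegative. So for each monomial $\rho$ the form
$$[f,g]_\rho=\mathbb E\big[\rho\,f(\sigma)\overline{g(\tau)}\big]$$
is positive semidefinite. This stays true if $f,g$ also depend on the products $r_xr_x'$.

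Let $\rho_1,\dots,\rho_4$ be $r_y^+r_z^+,\ r_y^-r_z^-,\ r_y^+r_z^-,\ r_y^-r_z^+$. Let $f_1=f_2=\sin(\sigma_y-\sigma_z)$ and $f_3=f_4=\cos(\sigma_y-\sigma_z)$. Then
$$\delta_{yz}:=G'(y,z)-\mathrm{Re}\,G(y,z)=2\sum_i[f_i,f_i]_{\rho_i}.$$
Shifting the angles in the $f_i$ shows that $|G|\le G'$. This remains valid if bonds are deleted from the first system. Keeping only a path from $x$ to $y$, we see that $G'(y,x)$ has a positive lower bound depending only on $y-x$.

With $g=r_xr'_x\,\mathrm e^{-i(\tau_y+\tau_z-2\tau_x)}$, direct substitution gives
$$G(y,x)G'(z,x)-G(z,x)G'(y,x)=2i[f_1,g]_{\rho_1}-2i[f_2,g]_{\rho_2}+2[f_3,g]_{\rho_3}-2[f_4,g]_{\rho_4}.$$
The Schwarz inequality therefore yields

$$|G(y,x)G'(z,x)-G(z,x)G'(y,x)|^2\le2\delta_{yz}\,G(x,x)\,\langle\bar\phi_y\bar\phi_z\phi_x^2\rangle'.\tag{8}$$

Now draw boundary values independently from two admissible states, and let $\eta'$ be the sum of their moduli. As the box grows, boundary values change the pressure by $o(1)$ in probability, and the averaged fourth moments stay bounded [15]. By convexity and regularity, the energy per site tends to $p'(\beta)$ in all three systems.

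Choose $x$ uniformly in the box. Then $\delta_{yz}\to0$ in probability for each bond at a fixed displacement from $x$. Hence $G(y,x)/G'(y,x)\to1$ when $y$ neighbours $x$. By (8) this limit propagates, bond by bond, to every fixed displacement. The two unprimed functions are uniformly integrable, so their means agree. These means are the two-point functions of the two states. ∎

Let $\kappa=p'(\beta)/d$ be the common nearest-neighbour correlation. Let $m^2$ be the common limit of $\langle|\phi_q|^2\rangle$ as the cube $q$ grows. Ergodic components of admissible states are admissible, so each has $|\langle\phi\rangle|=m$. By the $L^2$ ergodic theorem, every admissible state satisfies

$$\big\langle(|\phi_q|-m)^2\big\rangle\le\langle|\phi_q|^2\rangle-m^2,\tag{9}$$

and the right side tends to zero independently of the state. The infrared bound [12], which follows from (5), gives

$$\kappa\le\langle|\phi_0|^2\rangle\le m^2+\frac{2W_d}{\beta},\qquad W_d=\int_{[-\pi,\pi]^d}\frac{d^dk}{(2\pi)^d}\,\frac1{\sum_\mu(2-2\cos k_\mu)}.\tag{10}$$

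Since $\langle|\phi_0|^2\rangle\ge\int|\phi|^2d\nu$, we have $m>0$ for large $\beta$. From now on we assume only that $m>0$. Fix a small $\varepsilon>0$ and put $m_1=m-3\varepsilon$.

Call a cube $q$ *weak* if $|\phi_q|<m-2\varepsilon$.

**Lemma 2.** *For large $a$ and $L$, any $k$ given cubes of a partition into cubes of side $a$ are all weak with probability at most $(2\exp(-ca^{d-2}))^k$.*

*Proof.* Let $S\phi(x)$ be the average over the cube of side $a_0$ with corner $x$, and put
$$\chi_x=\min\{1,(m-|S\phi(x)|)_+/\varepsilon\}.$$
By (9), for large $a_0$ every admissible state has $\langle\chi_0\rangle\le1/8$.

Tilt $\langle\cdot\rangle_0$ by $\exp(t\sum_x\chi_x)$. The relative entropy is at most $tL^d$, so fourth moments stay bounded. Every limit as $t\to0$ and $L\to\infty$ is therefore admissible. Hence for some $t>0$ and all large $L$, the tilted mean of $\chi_0$ is at most $1/4$. By convexity, $\langle\exp(t\sum\chi_x)\rangle_0\le\exp(tL^d/4)$. So $\sum\chi_x\ge L^d/2$ has probability at most $\exp(-tL^d/4)$.

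Suppose instead that $\sum\chi_x<L^d/2$ and that all cubes are weak. Let $P\phi$ replace $\phi$ by its average on each cube. Then $\|(S-P)\phi\|^2\ge\varepsilon^2L^d/2$. Write $(S-P)\phi=T\nabla\phi$. By the Poincaré inequality and (7), we can take $\|T\|\le Ca$ and $\mathrm{Tr}\,T^*T\le Ca_0^{2-d}L^d$, with $C$ independent of $a_0$. Choose $a_0$ large, and use (5) and (6) with parameter $c/a^2$. This case then has probability at most $\exp(-cL^d/a^2)$.

Thus all cubes are weak with probability at most $2\exp(-cL^d/a^2)$. The lemma follows from (3). ∎

### C. The energy of a block

Fix an integer $K>(d+1)^2$. For a large power of two $n$, define three lengths
$$a=n^{d+1},\qquad b=n^K,\qquad R=nb .$$
A *block* $Q$ is a cube of side $R$. It is divided into *cells* $\Delta$ of side $b$, and these into cubes $q$ of side $a$.

The gradient energy of $\phi$ is dominated by short-distance fluctuations. We remove them by setting
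$$D_Q(\phi)=\min\Big\{\tfrac\beta2\|\nabla\psi\|_Q^2:\ |\psi_q-\phi_q|\le n^{-d/2}\text{ for all }q\subset Q\Big\}.$$
We also record the defects,
$$\mathcal N_Q(\phi)=\#\{\text{weak }q\subset Q\}+\sum_{\Delta\subset Q}\big(\|\phi\|_\Delta^2-C_0b^d\big)_+,$$
where $C_0$ is a large constant. The block energy is
$$\mathcal E_Q=(1-2\varepsilon)D_Q+\varepsilon\mathcal N_Q .$$
It is invariant under reflections of $Q$ and constant changes of phase.

**Lemma 3.** *Partition the lattice into blocks. Suppose $U=\exp i(\alpha_Q+\nabla\lambda_Q)$ on each $Q$, with $\alpha_Q,\lambda_Q$ real, and put $\phi^Q=\mathrm e^{-i\lambda_Q}\phi$. For large $n$ and $L$,*
$$Z\Big(U;\exp\sum_Q\mathcal E_Q(\phi^Q)\Big)\le Z(1)\exp\sum_Q\big(1+C\|\alpha_Q\|^2\big).$$

*Proof.* We first show that

$$\Big\langle\exp\sum_QD_Q\Big\rangle_0\le\exp\big((L/R)^d\big),\qquad\Big\langle\exp\sum_Q\mathcal N_Q\Big\rangle_0\le\exp\big((L/R)^d\big).\tag{11}$$

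By (7), $\phi_q-\phi_Q=(g_q,\nabla\phi)$ for a real gradient $g_q$ on $Q$ with $\|g_q\|^2\le Ca^{2-d}$. Put $h_\zeta=\sum_q\zeta_qg_q$ for complex $\zeta_q$. Imposing $\psi_Q=\phi_Q$ and applying Lagrange duality, we get
$$D_Q\le\sup_\zeta\Big[\mathrm{Re}(h_\zeta,\nabla\phi)-\frac{\|h_\zeta\|^2}{2\beta}-\frac{n^{-d/2}}{\sqrt2}|\zeta|_1\Big].$$
Here $|\zeta|_1$ is the sum of the moduli of all real and imaginary parts.

We make the supremum discrete by a variant of Maurey's sampling argument [16]. Round each real coordinate independently to an adjacent multiple of $\eta=c_0n^{-d/2}a^{d-2}$, preserving its mean. The linear term and $|\zeta|_1$ keep their means. The mean of $\|h_\zeta\|^2$ grows by at most $C\eta a^{2-d}|\zeta|_1$. So for small $c_0$,
$$\exp D_Q\le\sum_\zeta\exp\Big[\mathrm{Re}(h_\zeta,\nabla\phi)-\frac{\|h_\zeta\|^2}{2\beta}-\frac{n^{-d/2}}2|\zeta|_1\Big],$$
where all coordinates of $\zeta$ run over $\eta\mathbb Z$.

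Multiply over $Q$ and apply (5). Since $n^{-d/2}\eta\ge c_0n$, the expectation is at most $(1+C\mathrm e^{-cn})^{2(L/a)^d}$. As $R/a$ is a power of $n$, this proves the first bound in (11).

For the second bound, separate the two parts of $\mathcal N_Q$ by the Schwarz inequality and expand the products over cubes and cells. Lemma 2 bounds the first factor by $(1+C\exp(-ca^{d-2}))^{(L/a)^d}$. Using $\mathrm e^{x_+}\le1+\mathrm e^x$ and (4), the second is at most $(1+\exp(-b^d))^{(L/b)^d}$ for large $C_0$. This proves (11).

Next let
$$Y_\alpha=\exp\Big(\beta\sum_{xy}\mathrm{Re}\,(\mathrm e^{-i\alpha_{xy}}-1)\bar\phi_x\phi_y\Big).$$
By (4), $\langle Y_\alpha\rangle_0\le1$ for every $\alpha$. Taylor's formula gives
$$Y_\alpha^{1/\varepsilon}\le Y_{2\alpha/\varepsilon}^{1/2}\exp\Big(C\sum_{xy}\min(\alpha_{xy}^2,1)(|\phi_x|^2+|\phi_y|^2)\Big).$$
The Schwarz inequality and (4) then yield $\langle Y_\alpha^{1/\varepsilon}\rangle_0\le\exp(C\|\alpha\|^2)$.

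Finally change variables to $\phi^Q$ in each block and apply (3). Each resulting partition function is $Z(1)\langle Y_\alpha\exp\sum\mathcal E_{Q'}\rangle_0$, where $\alpha$ is the reflected extension of one $\alpha_Q$. Hölder's inequality with weights $1-2\varepsilon,\varepsilon,\varepsilon$ completes the proof. ∎

### D. Energy bounds vorticity

The next lemma is a lattice Jacobian estimate of the Jerrard–Soner type [17]. We prove it by decomposing the Coulomb energy into discs, as Fefferman and de la Llave did in three dimensions [18].

For $|u|\le1$ define the current $j_{xy}=\mathrm{Im}\,\bar u_xu_y$. Then $|j|\le|\nabla u|$. On a plaquette with corners $1,2,3,4$ we have $\mathrm{curl}\,j=\mathrm{Im}\,(\bar u_3-\bar u_1)(u_4-u_2)$, so in each lattice plane

$$\sum_p|\mathrm{curl}\,j(p)|\le2\|\nabla u\|^2.\tag{12}$$

**Lemma 4.** *Let $|u|\le1$ on a square of $\mathbb Z^2$, and let $1\le s_0<s_1$. Let $|w|\le1$ be $\Lambda$-Lipschitz on the plane and supported in the square, at distance more than $s_1+2$ from its boundary. Then*
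$$\log\frac{s_1}{s_0}\,\Big|\sum_pw(p)\,\mathrm{curl}\,j(p)\Big|\le\Big(1+\frac C{s_0}+C\Lambda s_1\Big)\|\nabla u\|^2+\frac C{s_0}\big\|1-|u|\big\|^2 .$$

*Proof.* Extend $j$ by zero. Let $I(z,s)$ be the sum of $\mathrm{curl}\,j$ over plaquettes with centre within distance $s$ of $z\in\mathbb R^2$.

The disc has Fourier transform $2\pi sJ_1(s|k|)/|k|$, and
$$2\int_t^\infty J_1(s)^2\,\frac{ds}s=J_0(t)^2+J_1(t)^2\le\min(1,C/t).$$
Also $|\widehat{\mathrm{curl}\,j}(k)|\le|k_0|\,|\hat j(k_0)|$, where $k_0\in[-\pi,\pi]^2$ represents $k$ modulo $2\pi$. Apply Plancherel's theorem, using the bound $1$ when $k=k_0$ and the bound $C/t$ otherwise. This gives

$$\int_{s_0}^{s_1}\frac{ds}{s^3}\int I(z,s)^2\,dz\le2\pi^2\Big(1+\frac C{s_0}\Big)\|\nabla u\|^2.\tag{13}$$

On each bond, $j$ differs from the principal phase difference of $u$ by at most
$$C\big(|\nabla u|^2+(1-|u_x|)^2+(1-|u_y|)^2\big).$$
Phase differences sum to a multiple of $2\pi$ around closed curves. A given bond lies on the boundary of the chosen set of plaquettes for a set of $z$ of area at most $4s$. Hence
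$$\int_{\mathrm{supp}\,w}\mathrm{dist}(I,2\pi\mathbb Z)\,dz\le Cs\big(\|\nabla u\|^2+\|1-|u|\|^2\big).$$
By (12) and the Lipschitz bound,
$$\int_{\mathrm{supp}\,w}|I|\,dz\ge\Big|\int wI\,dz\Big|\ge\pi s^2\Big(\Big|\sum_p w\,\mathrm{curl}\,j\Big|-2\Lambda s\|\nabla u\|^2\Big).$$
Every real number satisfies $2\pi|I|\le I^2+2\pi\,\mathrm{dist}(I,2\pi\mathbb Z)$. Integrate this against $s^{-3}ds\,dz$ and use the last three displays. ∎

## III. Gauged case

### A. The model and the result

We now integrate over the electromagnetic field. A configuration is a pair $(U,\Theta)$. Here $\Theta_p\in\mathbb R$ is the flux through the plaquette $p$, and $\exp(i\Theta_p)$ equals the product of $U$ around $p$. The form $\Theta$ is closed, so there are no monopoles. The reference measure is Haar measure in $U$ times counting measure in $\Theta$, as in [19].

On any cube smaller than the torus, $U=\mathrm e^{iA}$ and $\Theta=\mathrm{curl}\,A$ for a real $A$, which is unique up to the gradient of a $2\pi\mathbb Z$-valued function. So this is the usual noncompact theory, summed over the number of flux quanta through the torus.

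Let $B_p=B$ on plaquettes parallel to the $(1,2)$ plane and $B_p=0$ otherwise. The free energy is defined by
$$\mathrm e^{-F(B)}=\int\exp\Big(-\frac12\sum_p(\Theta_p/e-B_p)^2\Big)Z(U).$$
As in [2], the matter sees the total field, while the Maxwell action contains only its dynamical part.

Write $\langle\cdot\rangle$ for expectations at $B=0$. Let $\Phi$ be the sum of $\Theta_p$ over all $(1,2)$ plaquettes. Then $\Phi=2\pi NL^{d-2}$, where $N$ is the number of flux quanta, and

$$F(B)-F(0)=\tfrac12B^2L^d-\log\langle\exp(B\Phi/e)\rangle.\tag{14}$$

The logarithm is convex in $B$. By charge conjugation it is even, and hence nonnegative. Let $B_{c1}$ be the supremum of the fields for which it is $o(L^d)$.

**Theorem.** *Let $d\ge3$, and let $\beta$ be regular with $m>0$.*

*(a) Let $0<\gamma<m^2$ and let $e$ be small enough. There is $c(e)>0$ such that, for all large $L$ and all $|B|\le\frac12\beta\gamma\,e\log(1/e)$,*
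$$\tfrac12B^2L^d-\exp(-c(e)L)\le F(B)-F(0)\le\tfrac12B^2L^d .$$

*(b) Let $\gamma>\kappa$ and let $e$ be small enough. For $|B|\ge\frac12\beta\gamma\,e\log(1/e)$,*
$$\limsup_{L\to\infty}L^{-d}\big(F(B)-F(0)\big)<\tfrac12B^2 .$$

Together with (10), the theorem gives (1).

For part (a), choose $\varepsilon$ small and a power of two $M$ large, so that

$$\gamma\Big(\frac M{M-3}\Big)^d\le(1-5\varepsilon)m_1^2.\tag{15}$$

Let $n$ be the largest power of two with $n^{K+1+d}\le1/e$. For $K$ large and then $e$ small,

$$eR\le n^{-d},\qquad\log(b/a^{d+1})\ge(1-\varepsilon)\log(1/e).\tag{16}$$

Thus blocks are somewhat smaller than the penetration depth. Below, $o(1)$ refers to $e\to0$, and $L$ is large depending on $e$.

### B. The block energy with a photon

In a block $Q$ choose the Coulomb gauge. That is, let $\lambda_Q$ minimize $\|A-\nabla\lambda\|_Q$, and put $\alpha_Q=A-\nabla\lambda_Q$. The quantity
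$$\mathcal G_Q=\mathcal E_Q(\phi^Q)+\|\alpha_Q\|^2$$
is gauge invariant and reflection invariant, and it depends only on the fields in $Q$.

**Lemma 5.** *For every set $X$ of blocks from one partition,*
$$\Big\langle\exp\sum_{Q\in X}\mathcal G_Q\Big\rangle\le\exp\big(o(1)\,b^{d-2}|X|\big).$$

*Proof.* The measure is reflection positive, for gauge invariant functions, in planes that bisect bonds. Indeed, gauge the cut bonds to $1$. The matter kernel across a cut is then positive definite. The gauge configurations on the two adjoining layers are elements $g,g'$ of an abelian group. Their kernel is a function of $g^{-1}g'$, namely the image of the Gaussian $\exp(-\|\xi\|^2/2e^2)$ under the homomorphism $\xi\mapsto(\mathrm e^{i\xi},\mathrm{curl}\,\xi)$. This function is a multiple of the convolution square of an even function, so it too is positive definite.

The chessboard estimate [11] therefore bounds the left side by
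$$\Big\langle\exp\sum_{\text{all }Q}\mathcal G_Q\Big\rangle^{|X|(R/L)^d}.$$

Let $\mathbb E_0$ denote the pure Maxwell expectation. Under it, $\Theta$ is the orthogonal sum of a Gaussian exact form and an independent discrete Gaussian constant form. Hence $\mathbb E_0\exp(h,\Theta)\le\exp(e^2\|h\|^2/2)$, by Poisson summation for the discrete part.

The field $\alpha_Q$ is the solution of least norm of $\mathrm{curl}\,\alpha=\Theta$ in $Q$, so $\alpha_Q=T\Theta$ with $T$ linear. The nonzero eigenvalues of $\mathrm{curl}^*\mathrm{curl}$ on $Q$ are among the numbers $\sum_\mu4\sin^2(\pi k_\mu/2R)$ with $0\ne k\in\{0,\dots,R-1\}^d$, each $k$ occurring at most $d$ times. Thus $\|T\|^2\le CR^2$ and $\mathrm{Tr}\,T^*T\le CR^d$. Since $eR\to0$, Lemma 3 and (6) give
$$\mathbb E_0\,Z\Big(U;\exp\sum_Q\mathcal G_Q\Big)\le Z(1)\exp\big((L/R)^d+Ce^2L^d\big).$$

For the normalization, restrict to exact $\Theta$. This sector has $\mathbb E_0$-probability at least $L^{-C}$. In it, $U$ is gauge equivalent to $\exp i(\alpha+\alpha_0)$, where $\alpha_0$ is a constant form with components at most $\pi/L$ and $\|\alpha\|^2$ has mean at most $Ce^2L^d$. Jensen's inequality gives $Z(U)\ge Z(1)\exp(-C\|\alpha+\alpha_0\|^2)$. A second use of Jensen's inequality, together with (4), yields

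$$Z(1)\exp(-Ce^2L^d-CL^{d-2})\le\mathbb E_0Z(U)\le Z(1).\tag{17}$$

For large $L$ the exponent per block is therefore at most $C(1+e^2R^d)$. By (16) this is $o(b^{d-2})$. ∎

### C. Vortices

The cells $\Delta_y$, with corners $y\in b\mathbb Z^d$, are the sites of a coarse lattice. We use the averaging operations of [20].

For a coarse bond $k=(y,y')$, let $A^c(k)$ be the average over $x\in\Delta_y$ of the sum of $A$ along the straight line from $x$ to $x+y'-y$. Then $\mathrm{curl}\,A^c$ is an average of fluxes through $b\times b$ squares.

Let $\lambda_y$ be the minimizer of $\|A-\nabla\lambda\|_{\Delta_y}$ with mean zero. Let $\Psi_y$ be the average of $\mathrm e^{-i\lambda_y}\phi$ over $\Delta_y$, which is almost surely nonzero. On positively oriented coarse bonds define
$$\omega(k)=\arg\big(\bar\Psi_y\,\mathrm e^{-iA^c(k)}\Psi_{y'}\big)\in(-\pi,\pi],\qquad v=\frac1{2\pi}\mathrm{curl}(\omega+A^c).$$

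A gauge transformation acts on $\Psi$ and $A^c$ through its cell averages. So $\omega$ and $v$ are gauge invariant and globally defined. The vorticity $v$ is a closed, integer-valued form on the coarse plaquettes $P$, and
$$\Phi=2\pi b^{d-2}\sum_{P\parallel(1,2)}v(P).$$

Now consider all blocks with corners in $(R/M)\mathbb Z^d$. They form $M^d$ partitions. On $[0,R]$, take the trapezoid that vanishes within $R/M$ of the ends, equals $1$ at distance at least $2R/M$ from the ends, and is linear in between. Let $w_Q$ be the product of these trapezoids over the coordinates of $Q$. Then $\sum_Qw_Q=(M-3)^d$. Evaluating $w_Q$ at the corner of $P$, put
$$V_Q=2\pi b^{d-2}\sum_{P\parallel(1,2)}w_Q(P)\,v(P),\qquad\text{so that}\qquad\sum_QV_Q=(M-3)^d\,\Phi .$$

Call $Q$ *active* if $v(P)\ne0$ for some $P$, of any orientation, whose four cells lie in $Q$. Inactive blocks have $V_Q=0$.

**Lemma 6.** *Let $0\le H'\le(1-5\varepsilon)\frac12\beta m_1^2\log(1/e)$. For small $e$, every active block satisfies*
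$$H'|V_Q|\le\mathcal G_Q-cb^{d-2}.$$

*Proof.* Work in the Coulomb gauge of $Q$, so that $A=\alpha$, and drop the index $Q$. Let $\psi$ attain the minimum defining $D$, and put $u=\psi/\max(|\psi|,m_1)$. Then $|u|\le1$ and $|\nabla u|\le|\nabla\psi|/m_1$.

On a cube $q$ that is not weak we have $|\psi_q|\ge m_1$. The Poincaré inequality therefore gives, on any union of cells,

$$\big\|1-|u|\big\|^2\le Ca^2\|\nabla\psi\|^2+a^d\mathcal N.\tag{18}$$

For a coarse bond $k=(y,y')$ define
$$E_k=b^{2-d}\big(\|\nabla\psi\|^2+\|\alpha\|^2+\mathcal N\big),$$
with all terms restricted to $\Delta_y\cup\Delta_{y'}$. Then $\sum_kE_k\le Cb^{2-d}\mathcal G$. If $j$ is the current of $u$, the Schwarz inequality gives $|\alpha^c(k)|+|j^c(k)|\le C\sqrt{E_k}$.

*Step 1: bonds of low energy.* Suppose $E_k\le\eta_0$, a small constant, and put $\rho=\sqrt{E_k}+n^{-d/2}$.

By minimality $\|\nabla\lambda_y\|\le\|\alpha\|_{\Delta_y}$, so $\lambda_y^2$ has mean at most $CE_k$ on $\Delta_y$. The mean of $|\phi|^2$ there is at most $C_0+1$. Hence $|\Psi_y-\phi_{\Delta_y}|\le C\sqrt{E_k}$. Also $|\phi_{\Delta_y}-\psi_{\Delta_y}|\le n^{-d/2}$.

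By the Poincaré inequality, $\psi$ is within $C\rho$ of $\Psi_y$ in root mean square on the two cells. By (18) and $a^d\le b^2$, it follows that $|\Psi_y|\ge m_1-C\rho$. Thus $u$ is within $C\rho$ of $\hat\Psi_y=\Psi_y/|\Psi_y|$ in root mean square on the two cells. The same holds for $\hat\Psi_{y'}$. Since $\alpha^c(k)$ is also small,

$$\vartheta_k:=\omega(k)+\alpha^c(k)=\arg(\hat\Psi_{y'}/\hat\Psi_y)=O(\rho).\tag{19}$$

If all four bonds of $P$ have $E_k\le\eta_0$, the integer $v(P)$ must vanish. An active block therefore has

$$\mathcal G\ge cb^{d-2}.\tag{20}$$

*Step 2: coarse and fine currents.* Put $t_y=\mathrm{Im}(u_{\Delta_y}/\hat\Psi_y)$. We claim that every coarse bond in $Q$ satisfies

$$\big|\omega(k)+\alpha^c(k)-j^c(k)+t_{y'}-t_y\big|\le C(E_k+n^{-d}).\tag{21}$$

If $E_k>\eta_0$, the left side is at most $\pi+2+C\sqrt{E_k}$, which suffices.

Otherwise, replace the factor $\bar u$ in $j=\mathrm{Im}\,\bar u\nabla u$ by $1/\hat\Psi_y$. This changes $j^c$ by $O(\rho^2)$, and the line sums then telescope:
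$$j^c(k)=\mathrm{Im}\big[(u_{\Delta_{y'}}-u_{\Delta_y})/\hat\Psi_y\big]+O(\rho^2).$$
Since $u_{\Delta_{y'}}/\hat\Psi_{y'}=1+O(\rho)$, equation (19) gives
$$\mathrm{Im}(u_{\Delta_{y'}}/\hat\Psi_y)=\vartheta_k+t_{y'}+O(\rho^2).$$
This proves (21).

*Step 3: summation.* The term $t_{y'}-t_y$ has zero curl. The weight $w$ changes by at most $C/n$ between neighbouring cells, and $Q$ contains at most $dn^d$ coarse bonds. Summing by parts and using (21),
$$V=b^{d-2}\sum_Pw(P)\,\mathrm{curl}\,j^c(P)+O(1/n)(\mathcal G+b^{d-2}).$$

The main term equals $\sum_p\tilde w(p)\,\mathrm{curl}\,j(p)$, summed over fine $(1,2)$ plaquettes. Here $\tilde w(p)$ is an average of values of $w$ within distance $Cb$ of $p$. By (12), replacing $\tilde w$ by $w$ costs $O(\mathcal G/n)$.

Apply Lemma 4 in each $(1,2)$ plane, with $s_0=a^{d+1}$, $s_1=b$ and $\Lambda\le C/R$. By (16) and (18),
$$|V|\le\frac{2D/(\beta m_1^2)+o(1)\,\mathcal G}{(1-\varepsilon)\log(1/e)}+O(1/n)(\mathcal G+b^{d-2}).$$
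Now $D\le\mathcal G/(1-2\varepsilon)$ and $H'=O(\log n)$. Hence
$$H'|V|\le(1-\varepsilon)\mathcal G+o(1)\,b^{d-2}.$$
Combining this with (20) proves the lemma. ∎

### D. Expulsion of weak fields

Call two blocks adjacent if they intersect, and split the active blocks into connected components.

For a component $\mathcal C$, let $v_{\mathcal C}$ be the restriction of $v$ to plaquettes lying in blocks of $\mathcal C$. Any block containing a plaquette with $v_{\mathcal C}\neq0$ is active and belongs to $\mathcal C$. Every coarse three-dimensional cube lies in some block, so $v_{\mathcal C}$ is closed. For the same reason,
$$\sum_{Q\in\mathcal C}V_Q=(M-3)^d\,2\pi b^{d-2}\sum_{P\parallel(1,2)}v_{\mathcal C}(P).$$

A closed form has the same flux through all parallel planes. If $\mathcal C$ has fewer than $L/R$ blocks, it misses some value of $x_3$, and the sum vanishes. Thus only long components carry flux.

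Let $H=|B|/e$. Then
$$\exp(H\Phi)\le\sum_X\prod_{Q\in X}\mathbf 1(Q\text{ active})\exp\big(H(M-3)^{-d}|V_Q|\big).$$
Here $X$ runs over unions of disjoint connected sets, each containing at least $L/R$ blocks. The empty union is included.

Apply Hölder's inequality over the $M^d$ partitions. The coefficient of $|V_Q|$ becomes $H'=H(M/(M-3))^d$, which by (15) is in the range of Lemma 6. Lemmas 5 and 6 then bound the expectation of the term $X$ by $\exp(-cb^{d-2}|X|)$.

There are at most $L^dC^k$ connected sets of $k$ blocks. For small $e$ we conclude that
$$\log\langle\exp(H\Phi)\rangle\le\sum_{k\ge L/R}L^dC^k\exp(-cb^{d-2}k)\le L^d\exp(-L/R).$$
With (14), this proves part (a).

Two consequences follow at once. First, by convexity, the mean induction tends to zero exponentially in $L$ for fields strictly inside this range. Second, by Markov's inequality, at zero applied field
$$\mathrm{Prob}(N=k)\le2\exp\big(-\pi\beta\gamma\,|k|\,L^{d-2}\log(1/e)\big).$$
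So flux tubes have tension at least $\pi\beta\gamma\log(1/e)$ per quantum, however many quanta are present.

### E. Penetration of stronger fields

Let $\ell$ be a power of two with $1\le e\ell<2$, and put $\theta=2\pi/\ell^2$. On the two-dimensional torus of side $\ell$, let $A$ be the solution of least norm of $\mathrm{curl}\,A=\theta-2\pi\delta_{p_0}$, where $p_0$ is one plaquette. Fourier transformation gives
$$\|A\|^2=\frac{4\pi^2}{\ell^2}\sum_{k\ne0}\frac1{4-2\cos k_1-2\cos k_2}=2\pi\log\ell+O(1).$$

Extend $A$ periodically, and independently of $x_3,\dots,x_d$. Change variables by $U\to U\mathrm e^{iA}$, and add $\theta$ to $\Theta$ on the $(1,2)$ plaquettes. This preserves the reference measure.

Put $\kappa_e=\langle\mathrm{Re}\,\bar\phi_x\bar U_{xy}\phi_y\rangle$. The flux and the current have mean zero, so Jensen's inequality gives
$$L^{-d}\log\langle\exp(H\Phi)\rangle\ge H\theta-\frac{\theta^2}{2e^2}-\frac{\beta(\kappa_e)_+}{2\ell^2}\big(2\pi\log\ell+C\big).$$

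By (17), the gauged pressure differs from $p$ by a constant independent of $\beta$ and an error $O(e^2+L^{-2})$, locally uniformly in $\beta$. It is convex in $\beta$ with derivative $d\kappa_e$. Regularity therefore gives $\kappa_e\to\kappa$ as $L\to\infty$ and then $e\to0$.

For large $L$ the right side is thus at least
$$\theta\Big[H-\tfrac12\beta(\kappa+o(1))\log(1/e)-C\Big].$$
This is positive, uniformly in $L$, under the hypothesis of part (b). The theorem is proved. ∎

## IV. Conclusions and Perspectives

The diamagnetic inequality places the rise in free energy per site somewhere between $0$ and $B^2/2$. We have shown that an ordered scalar field of small charge attains the upper end exactly, over a whole interval of fields, with a finite-volume error exponentially small in $L$.

The interval has the size predicted by the classical theory. With flux quantum $\Phi_0=2\pi/e$ and penetration depth $\lambda=(e^2\beta m^2)^{-1/2}$, the lower bound in (1) is, to leading order, Abrikosov's expression $(\Phi_0/4\pi\lambda^2)\log\lambda$. The two sides of (1) differ by $W_d$ for every interaction, so their ratio tends to one deep in the ordered phase.

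For $d=3$ and $d=4$ the theorem describes the vacuum of lattice scalar electrodynamics in $2+1$ and $3+1$ dimensions. For $d=3$ it also describes a Ginzburg–Landau superconductor with all thermal fluctuations of the order parameter and the magnetic field included.

Some questions remain open. We expect the ratio in (1) to converge to half the helicity modulus of the ungauged field, but we have proved only the two bounds. The allowed charge depends on $\beta$, so our argument does not reach the critical point or the continuum limit. We have not treated a finite Euclidean time direction, or the arrangement of the flux above $B_{c1}$.
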